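# The exact exponent of Closest String over every alphabet

Claude

*Autonomous unpublished manuscript*

**Abstract.** Closest String asks for a string within Hamming distance $d$ of each of $n$ given strings of length $L$ over an alphabet of size $q$. We show that, under the Strong Exponential Time Hypothesis (SETH), its optimal dependence on $d$ is $\beta_q^{\,d}$, where
$$\beta_q=q^{q/(q-1)}.$$
We give a randomized algorithm with this running time, a deterministic algorithm with the same exponential rate, and a matching lower bound for every $q\ge2$. The optimal rate was previously known only for randomized algorithms with $q=2$. The lower bound also rules out time $q^{(1-\varepsilon)L}$, which answers a question of Abboud, Fischer, Goldenberg, Karthik C. S. and Safier.

## 1. Introduction

Let $\Sigma=\{0,\dots,q-1\}$. Write $\Delta$ for Hamming distance and $B(y,k)$ for the Hamming ball of radius $k$ around $y$. In **Closest String** we are given a set $X\subseteq\Sigma^L$ of $n$ strings and an integer $1\le d\le L$. We must find a *center*, meaning a point of $\bigcap_{x\in X}B(x,d)$, or report that none exists. The notation $O^*$ hides factors polynomial in $n$, $L$ and $q$, and $\log$ is to base 2.

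### Previous results

**Algorithms.** Gramm, Niedermeier and Rossmanith [9] gave an $O^*(d^d)$ algorithm, and Ma and Sun [14] gave an $O^*((16q)^d)$ algorithm. After several improvements, including [2, 3], Chen, Ma and Wang [4] obtained randomized algorithms with base 5 for $q=2$ and base roughly $2q$ for larger alphabets.

In 2026, Fischer and Habib [8] reached randomized time $O^*(4^d)$ for $q=2$. They named larger alphabets and Closest Substring as the next targets. The best deterministic bound we know of for $q=2$ is $O^*(6.16^d)$, due to Yuasa, Chen, Ma and Wang [18].

**Lower bounds.** Lokshtanov, Marx and Saurabh [13] excluded times $2^{o(d\log q)}$ and $2^{o(d\log d)}$ under the Exponential Time Hypothesis. For $q=2$, Abboud et al. [1] excluded time $O^*(2^{(1-\varepsilon)L})$ under SETH. As noted in [8], their proof shows that the base 4 is optimal.

The first open question of [1] asks whether time $O^*(q^{(1-\varepsilon)L})$ is possible for $q>2$. The authors explain that their reduction meets a barrier there, because closeness and remoteness can be exchanged only over the binary alphabet.

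### New results

**Theorem 1.** Closest String has a randomized algorithm with one-sided error and running time $O^*(\beta_q^{\,d})$. The alphabet size may be part of the input.

**Theorem 2.** For each fixed $q$, Closest String can be solved deterministically

- in time $O^*\big(\beta_q^{\,d}\,2^{O(\sqrt d\log d)}\big)$;
- for each fixed $\varepsilon>0$, in time $O^*((\beta_q+\varepsilon)^d)$ and polynomial space.

SETH states that for every $\varepsilon>0$ there is a $k$ such that $k$-SAT on $N$ variables cannot be solved in time $O(2^{(1-\varepsilon)N})$. Our reduction is deterministic. The lower bounds therefore apply to deterministic or randomized algorithms, according to which version of SETH is assumed.

Call an integer function $q(L)$ *regular* if it is computable in time $\mathrm{poly}(L)$, satisfies $2\le q(L)=o(L)$, and has $\log q(L+1)/\log q(L)\to1$. Every constant $q\ge2$ is regular.

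**Theorem 3.** Assume SETH, and let $q=q(L)$ be regular and $\varepsilon>0$. Then Closest String cannot be solved in time $O^*(q^{(1-\varepsilon)L})$, even on instances with $d\le(1-1/q)L$. For constant $q$, this holds even when $n\le CL$, for some constant $C=C(q,\varepsilon)$.

**Corollary 4.** Assume SETH and let $0<\varepsilon<1$.

1. For no fixed $q\ge2$ can Closest String be solved in time $O^*((\beta_q-\varepsilon)^d)$.
2. Over unbounded alphabets it cannot be solved in time $O^*(d^{(1-\varepsilon)d})$. Thus the algorithm of [9] has the optimal constant in its exponent.

*Proof.* If $d\le(1-1/q)L$, then $\beta_q^d\le q^L$, which gives part 1. For part 2, take $q=\max\{2,\lceil L^{1-\varepsilon/2}\rceil\}$. Then $d^{(1-\varepsilon)d}\le L^{(1-\varepsilon)L}\le q^{(1-\varepsilon/2)L}$. ∎

The table compares the bases of the exponential in $d$.

| Setting | Previous base | New base, optimal under SETH |
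|---|---|---|
| $q=2$, deterministic | 6.16 [18] | 4 |
| $q=4$ (DNA) | about 9.81, randomized [4] | $4^{4/3}<6.35$, also deterministic |
| $q=20$ (proteins) | about 40.1, randomized [4] | $20^{20/19}<23.42$, also deterministic |

The two figures from [4] are quoted from memory, and no proof depends on them. Section 6 shows that $\beta_q$ is also the optimal base for Closest Substring.

### Method and credit

Our starting point is an idea of Junnila, Laihonen and Lehtilä [12, Section 4] from Levenshtein's sequence reconstruction problem. They cover an intersection of Hamming balls by a few smaller balls, whose centers form a covering code on a small set of coordinates.

The solution set of Closest String is such an intersection, and we apply their covering step repeatedly. They find the coordinate set by the Sauer–Shelah lemma, whereas ours comes from an input string that is too far from the current guess. We allow balls of different radii and charge $\lambda^{-k}$ for a ball of radius $k$, while $\lambda$ decreases slowly from 1 towards 0. An exact identity, (3) below, gives the price of each step. Sampling from the resulting fractional covers proves Theorem 1, and rounding them to covering codes proves Theorem 2.

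Products of short covering codes were used to derandomize local search for SAT in [7, 16]. The final phases of our two algorithms come from [9] and [14].

The lower bound uses balanced blocks, as in [1]. Its new ingredient is to store Boolean variables in the *set of positions* of each symbol, using a code in the style of write-once memories [17].

## 2. One round of shrinking

For $x,y,z\in\Sigma^L$, let $a,b,c,e$ count the coordinates of the following four kinds:

- $a$: $z_i=x_i\ne y_i$;
- $b$: $z_i=y_i\ne x_i$;
- $c$: $x_i,y_i,z_i$ are pairwise distinct;
- $e$: $x_i=y_i\ne z_i$.

Let $P=\{i:x_i\ne y_i\}$. Then
$$|P|=\Delta(x,y)=a+b+c,\qquad \Delta(y,z)=a+c+e,\qquad \Delta(x,z)=b+c+e. \tag{1}$$
We say that $y$ *violates* $x$ if $\Delta(x,y)>d$. If $y$ violates $x$ and $\Delta(x,z)\le d$, then (1) gives $a>e$.

Fix $0<\mu<\lambda\le1$. Put $Z(u)=1+(q-1)u$ and
$$\rho=\rho(\lambda,\mu)=\frac{1+\lambda^2/\mu+(q-2)\lambda}{Z(\mu)}.$$
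Direct expansion gives
$$\rho-1=\frac{q(\lambda-\mu)+(\lambda-\mu)^2/\mu}{Z(\mu)}\ge0,\qquad
\lambda-\mu\rho=\frac{(\lambda-\mu)(1-\lambda)}{Z(\mu)}\ge0. \tag{2}$$

For $i\in P$, define $w_i(y_i)=1$, $w_i(x_i)=\lambda^2/\mu$, and $w_i(\sigma)=\lambda$ for the other $q-2$ symbols $\sigma$. Set
$$\pi_i(\sigma)=\frac{w_i(\sigma)/\rho-\mu}{1-\mu}.$$
These numbers are nonnegative, since $w_i(\sigma)\ge\lambda\ge\mu\rho$. They sum to $(Z(\mu)-q\mu)/(1-\mu)=1$.

To *resample $y$ against $x$* is to form a string $y'$ by drawing $y'_i$ from $\pi_i$ independently for $i\in P$, and keeping $y'_i=y_i$ elsewhere.

**Lemma 5.** If $y$ violates $x$ and $\Delta(x,z)\le d$, then
$$\mathbb E\,\mu^{\Delta(y',z)}\ge\rho^{-d}\lambda^{\Delta(y,z)}.$$

*Proof.* The expectation factors over the coordinates. A coordinate $i\in P$ contributes $\mu+(1-\mu)\pi_i(z_i)=w_i(z_i)/\rho$. The coordinates outside $P$ contribute $\mu^e$ in total. So the expectation equals
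$$\mu^e\Big(\frac{\lambda^2}{\mu}\Big)^a\lambda^c\rho^{-(a+b+c)}
=\lambda^{a+c+e}\,\rho^{-(b+c+e)}\Big(\frac{\lambda}{\mu\rho}\Big)^{a-e}. \tag{3}$$
The identity is checked by comparing the exponents of $\lambda$, $\mu$ and $\rho$. The lemma now follows from (1), (2) and $a>e$. ∎

**The schedule.** For an integer $R\ge1$, put $\lambda_t=(1+1/R)^{-t}$. Let $T$ be the least integer with $\lambda_T\le1/(qR)$, so that $T=O(R\log(qR))$. Round $t\in\{1,\dots,T\}$ uses $(\lambda,\mu)=(\lambda_{t-1},\lambda_t)$. Write $\rho_t=\rho(\lambda_{t-1},\lambda_t)$.

**Lemma 6.** $\prod_{t=1}^T\rho_t\le\beta_q^{\,1+2/R}$.

*Proof.* Let $\eta=1/R$. In each round $\lambda-\mu=\eta\mu$, and $Z(u)\le(1+\eta)Z(\mu)$ for $u\in[\mu,\lambda]$. By (2) and $q\ge2$,
$$\ln\rho_t\le\rho_t-1=\frac{(q+\eta)(\lambda-\mu)}{Z(\mu)}
\le\Big(1+\frac\eta2\Big)(1+\eta)\int_\mu^\lambda\frac{q\,du}{Z(u)}.$$
The factor before the integral is at most $1+2\eta$. Sum over the rounds and use
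$$\int_0^1\frac{q\,du}{1+(q-1)u}=\frac{q}{q-1}\ln q=\ln\beta_q. \qquad ∎$$

## 3. The randomized algorithm: proof of Theorem 1

Take $R=(d+1)\lceil\log q\rceil$. A *trial* starts from any string $y$, and stops successfully as soon as $y$ is a center. It has two phases.

1. For $t=1,\dots,T$, choose a violated $x\in X$ and resample $y$ against $x$ with the parameters of round $t$.
2. Repeat $L$ times: choose a violated $x\in X$ and any $d+1$ coordinates where $x$ and $y$ differ. Pick one of these coordinates $i$ uniformly at random and set $y_i=x_i$.

Suppose that a center $z$ exists. In each step of phase 2, at least one of the $d+1$ coordinates has $x_i=z_i$. So the step decreases $\Delta(y,z)$ with probability at least $1/(d+1)$.

Let $S_t(y)$ be the probability of success when the string after $t$ rounds is $y$. Since $\lambda_T\le1/(d+1)$, we have $S_T(y)\ge\lambda_T^{\Delta(y,z)}$. Backward induction on $t$ gives
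$$S_t(y)\ge\lambda_t^{\Delta(y,z)}\prod_{j=t+1}^T\rho_j^{-d}.$$
Indeed, if $y$ is a center then $S_t(y)=1$. Otherwise $S_t(y)=\mathbb E\,S_{t+1}(y')$, and Lemma 5 applies.

Now $\lambda_0=1$ and $\beta_q\le q^2$, so Lemma 6 yields
$$S_0(y)\ge\beta_q^{-d}\,q^{-4d/R}\ge\beta_q^{-d}/16.$$

All probabilities used are rational numbers of polynomial bit length. A trial can therefore be simulated with fair coins in polynomial time, with total variation error at most $q^{-2d}/32$. Hence $O(\beta_q^d)$ independent trials find a center with probability at least $2/3$. Every output is checked to be a center, so the error is one-sided. ∎

## 4. The deterministic algorithm: proof of Theorem 2

### Covering an intersection of two balls

For an integer $m\ge1$, let $K=(m+1)^3(1+m\ln q)$.

**Lemma 7.** Let $0<\mu<\lambda\le1$ be rational. Suppose that $y$ violates $x$ and that $0\le k\le d$. Then $B(x,d)\cap B(y,k)$ is covered by balls $B(y^{(j)},k_j)$ with $0\le k_j\le d$ and
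$$\sum_j\mu^{-k_j}\le G\lambda^{-k},\qquad\text{where } G=(d+1)K^{\lceil2d/m\rceil}\rho^d.$$
The balls can be listed in time $O^*(G\lambda^{-k})$ and polynomial working space, using a table that depends only on $q,m,\lambda,\mu$. The table can be built in time $q^{3m}$ times a polynomial in $q$, $m$ and the bit lengths of $\lambda,\mu$.

*Proof.* If $|P|>2d$, the intersection is empty. Otherwise, split $P$ into $h\le\lceil2d/m\rceil$ blocks of length at most $m$. Rename the symbols in each coordinate of $P$ so that $y_i=0$ and $x_i=1$. All the $\pi_i$ then equal one distribution $\pi$. Define the *cost* of a ball of radius $r$ to be $\mu^{-r}$.

*Covering one block.* The *type* $\tau=(a',b',c')$ of a word $u\in\Sigma^\ell$, where $\ell\le m$, records its numbers of ones, zeros and other symbols. Let $U_\tau$ be the set of words of type $\tau$. As in Lemma 5, every $u\in U_\tau$ satisfies
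$$\sum_{v\in\Sigma^\ell}\pi^{\otimes\ell}(v)\,\mu^{\Delta(v,u)}
=f_\tau:=(\lambda^2/\mu)^{a'}\lambda^{c'}\rho^{-\ell}.$$
For $v\in\Sigma^\ell$ and $0\le r\le\ell$, give the ball $B(v,r)$ the fractional weight $\pi^{\otimes\ell}(v)\mu^r/f_\tau$. Every $u\in U_\tau$ is then covered with total weight at least 1. The total cost of this fractional cover is $F=(\ell+1)/f_\tau$.

We round it by the greedy method [6]. When $M$ words remain uncovered, averaging over the fractional cover gives a ball whose cost per newly covered word is at most $F/M$. Repeatedly choosing a ball with the best such ratio therefore produces a covering code $\mathcal C_\tau$ for $U_\tau$ of cost at most
$$F\,(1+\ln|U_\tau|)\le\frac{(m+1)(1+m\ln q)}{f_\tau}. \tag{4}$$
There are at most $q^m$ greedy steps, each comparing at most $(m+1)q^m$ balls with at most $q^m$ words. The table consists of all the codes $\mathcal C_\tau$.

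*Combining the blocks.* A *profile* consists of a type $\tau_i$ for each block $i$ and an integer $0\le e\le d$. There are at most $(d+1)(m+1)^{2h}$ profiles. Let $(a,b,c)=\sum_i\tau_i$. Call the profile *admissible* if
$$a+c+e\le k\quad\text{and}\quad b+c+e\le d.$$
Since $a+b+c=|P|>d$, an admissible profile has $a>e$. By (2) and (3), it satisfies
$$\mu^e\prod_i f_{\tau_i}\ge\lambda^k\rho^{-d}. \tag{5}$$

For each admissible profile and each choice of balls $B(v_i,r_i)\in\mathcal C_{\tau_i}$, output one ball of radius $e+\sum_i r_i$. Its center equals $v_i$ on block $i$ and equals $y$ outside $P$.

Every $z\in B(x,d)\cap B(y,k)$ determines a profile, in which $e$ is its distance from $y$ outside $P$. This profile is admissible by (1), so $z$ is covered.

By (4) and (5), the balls from one profile have total cost at most
$$\big((m+1)(1+m\ln q)\big)^h\rho^d\lambda^{-k}.$$
Summing over the profiles gives at most $G\lambda^{-k}$. Each ball costs at least 1, so the same quantity bounds the number of balls. It also bounds the number of profiles, and the listing time follows.

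Finally, replace each output ball of radius greater than $d$ by $B(x,d)$. This preserves the covering property and lowers the cost. ∎

### The final phase

The next procedure is the halving method of Ma and Sun [14], analyzed in terms of our costs.

**Lemma 8.** Given $y$ and $0\le k\le d$, a deterministic polynomial-space procedure finds a center whenever $B(y,k)$ contains one. For every $\lambda\in(0,1]$, its running time is $O^*(\exp(8q\lambda d)\,\lambda^{-k})$.

*Proof.* If $y$ is a center, return it. Otherwise, choose a violated $x\in X$. Fail if $k=0$ or $|P|>2d$. In the remaining case, consider each $1\le j\le k$ and each $y'$ obtained by changing exactly $j$ coordinates of $y$ in $P$. Recurse on $(y',\min\{j,k-j\})$.

For correctness, let $z\in B(y,k)$ be a center. Let $y'$ equal $z$ on $P$ and $y$ elsewhere. Then $j=a+c>e$ and $j+e\le k$. Hence $\Delta(y',z)=e\le\min\{j,k-j\}$, as required.

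The radius at least halves in each call, so there are at most $\log d+1$ branching levels. We show by induction on $k$, simultaneously for all $\lambda$, that there are at most $\exp(8q\lambda d)\lambda^{-k}$ leaves. This is clear for a call with no children. Otherwise, apply the induction hypothesis with $\lambda/2$, and note that
$$(\lambda/2)^{-\min\{j,k-j\}}\le2^j\lambda^{j-k}.$$
The number of leaves is then at most
$$\exp(4q\lambda d)\,\lambda^{-k}\sum_j\binom{2d}{j}\big(2(q-1)\lambda\big)^j
\le\exp(8q\lambda d)\,\lambda^{-k}. \qquad ∎$$

### The search tree

We search a tree of balls depth first. The root, at level 0, is $B(x,d)$ for any $x\in X$.

At a node $B(y,k)$ of level $t-1<T$, return $y$ if it is a center. Otherwise, choose a violated input string, and take as children the balls given by Lemma 7 with the parameters of round $t$. At level $T$, run the procedure of Lemma 8.

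Every center lies in the root. A center that lies in an expanded node also lies in one of its children. So the algorithm finds a center if one exists.

Let $\Phi_t$ be the sum of $\lambda_t^{-k}$ over the nodes $B(y,k)$ at level $t$, and let $G_t$ be the value of $G$ in round $t$. Then $\Phi_0=1$ and $\Phi_t\le G_t\Phi_{t-1}$. Generating level $t$ takes time $O^*(G_t\Phi_{t-1})$. Since $\lambda_T\le1/(qR)$, the final phase takes total time $O^*(\exp(8d/R)\,\Phi_T)$.

By Lemma 6, the running time apart from building the $T$ tables is
$$O^*\Big(\beta_q^{\,d}\cdot\big(\beta_q^2\exp(8)\big)^{d/R}\cdot(d+1)^T\,K^{T\lceil2d/m\rceil}\Big). \tag{6}$$

For the first claim of Theorem 2, take $R=\lceil\sqrt d/\log(2d)\rceil$ and $m=\lceil d/3\rceil$. Then $T=O(\sqrt d)$, $K=\mathrm{poly}(d)$ and $\lceil2d/m\rceil\le6$. The factors after $\beta_q^d$ in (6) amount to $2^{O(\sqrt d\log d)}$. The tables take time $O^*(q^d)$, and $q\le\beta_q$.

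For the second claim, choose $\gamma>0$ with $\beta_q(1+\gamma)^2\le\beta_q+\varepsilon$. Fix a constant $R$ such that $(\beta_q^2\exp(8))^{1/R}\le1+\gamma$. This also fixes $T$. Since $K^{1/m}\to1$, we can then fix a constant $m$ with $K^{2T/m}\le1+\gamma$. Now (6) is $O^*((\beta_q+\varepsilon)^d)$. The tables have constant size, so the search uses polynomial space. ∎

## 5. The lower bound: proof of Theorem 3

Write $\operatorname{agr}(x,z)$ for the number of coordinates where $x$ and $z$ agree. Call a word of length $s=pq$ *balanced* if it contains each symbol exactly $p$ times.

For a nonzero symbol $\sigma$ and a $p$-element set $S\subseteq[s]=\{1,\dots,s\}$, let $u(\sigma,S)\in\Sigma^s$ be the word equal to $0$ on $S$ and to $\sigma$ elsewhere. For balanced $z$,
$$\operatorname{agr}(u(\sigma,S),z)=0\iff z^{-1}(\sigma)=S, \tag{7}$$
where $z^{-1}(\sigma)=\{i:z_i=\sigma\}$. Indeed, zero agreement forces $z^{-1}(\sigma)\subseteq S$, and both sets have size $p$. Conversely, if $z^{-1}(\sigma)=S$, then $z$ avoids $0$ on $S$ and avoids $\sigma$ outside $S$.

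So one string can test the position set of one symbol. The next lemma stores almost $s\log q$ bits in a balanced word, in such a way that each bit can be read from a single position set.

**Lemma 9.** For every $\delta>0$ there is an integer $p$ with the following property. For every $q\ge2$, with $s=pq$, one can compute in time $2^{O(s)}$ maps
$$\varphi_\sigma:\binom{[s]}p\to\{0,1\}^{r_\sigma}\qquad(\sigma=1,\dots,q-1)$$
such that:

1. $r:=\sum_\sigma r_\sigma\ge s\log q/(1+\delta)$;
2. for every choice of $v_\sigma\in\{0,1\}^{r_\sigma}$, there is a balanced word $z$ with $\varphi_\sigma(z^{-1}(\sigma))=v_\sigma$ for all $\sigma\ne0$.

*Proof.* Put
$$M_\sigma=\binom{(q-\sigma+1)p}{p},\qquad r_\sigma=\max\Big\{0,\Big\lfloor\log\frac{M_\sigma}{2s}\Big\rfloor\Big\}.$$
We construct $\varphi_\sigma$ so that, for every $U\subseteq[s]$ of size $(q-\sigma+1)p$, its restriction to the $p$-subsets of $U$ is surjective.

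This is trivial if $r_\sigma=0$. Otherwise, choose $\varphi_\sigma$ uniformly at random. A given value $v$ is missed on a given $U$ with probability
$$(1-2^{-r_\sigma})^{M_\sigma}\le\exp(-2s).$$
There are at most $4^s$ pairs $(U,v)$, so the expected number of missed pairs is less than 1. The method of conditional expectations finds a map with no missed pair in time $2^{O(s)}$. It fixes at most $2^s$ values, tries at most $2^s$ options for each, and evaluates a sum of at most $4^s$ explicit probabilities for each option.

For part 2, place the symbols $1,\dots,q-1$ in order. When $\sigma$ is placed, exactly $(q-\sigma+1)p$ positions are free. Some $p$-subset of them is mapped to $v_\sigma$, and we put $\sigma$ there. Fill the last $p$ positions with $0$.

For part 1, note that $\prod_\sigma M_\sigma=s!/(p!)^q$. This is the largest of at most $(s+1)^q$ multinomial coefficients that sum to $q^s$. Also $r_\sigma\ge\log M_\sigma-\log(4s)$. Therefore
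$$r\ge s\log q-2q\log(4pq)\ge s\log q\,\Big(1-\frac{2\log(8p)}p\Big).$$
It suffices to choose $p$ large in terms of $\delta$ alone. ∎

**Proposition 10.** Fix positive integers $k,D$ and a real $\delta>0$. Suppose we are given $q\ge2$ and a $k$-CNF formula on $N$ variables in which each variable occurs in at most $D$ clauses. In time $2^{O(q)}\mathrm{poly}(N)$ we can construct a Closest String instance over $\Sigma$ that has a center if and only if the formula is satisfiable, and that satisfies
$$L\le\frac{(1+\delta)N}{\log q}+O(q),\qquad d\le\Big(1-\frac1q\Big)L,\qquad n\le Nq^{O(1)}.$$
The implied constants depend only on $k$, $D$ and $\delta$.

*Proof.* We may assume that each clause is nonempty and has distinct variables. Take $p,s,r$ and the maps $\varphi_\sigma$ from Lemma 9. The unknown string $z$ consists of
$$J=\lfloor N/r\rfloor+kD+1$$
blocks $z_1,\dots,z_J$, each of length $s$. We first impose constraints with different radii, and equalize the radii in the last step.

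*Step 1: place the variables.* Each block has $r$ slots, one for each pair $(\sigma,i)$ with $\sigma\ne0$ and $1\le i\le r_\sigma$. Assign the variables greedily to distinct slots, so that two variables of a common clause never share a block. This is possible because, at each step, at most $\lfloor N/r\rfloor$ blocks are full and at most $kD$ blocks contain a conflicting variable.

If all blocks of $z$ are balanced, then $z$ encodes a truth assignment. The variable in slot $(\sigma,i)$ of block $j$ receives bit $i$ of $\varphi_\sigma(z_j^{-1}(\sigma))$. By Lemma 9, every assignment is encoded by some $z$.

*Step 2: enforce balance.* For $j\in[J]$ and $\sigma,\tau\in\Sigma$, let $x^{j,\sigma,\tau}$ equal $\tau$ throughout block $j$ and $\sigma$ everywhere else. Require
$$\operatorname{agr}(x^{j,\sigma,\tau},z)\ge Jp. \tag{8}$$
If all blocks are balanced, these constraints hold with equality.

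Conversely, suppose they all hold. The $q$ strings $x^{j,\sigma+t,\tau+t}$, with $t$ ranging over the residues modulo $q$, have total agreement $Js=qJp$ with $z$. So every constraint (8) is an equality. Fixing $j$ and $\sigma$ and varying $\tau$ shows that all symbols occur equally often in block $j$. Thus every block is balanced.

*Step 3: enforce the clauses.* Consider a clause with $\ell\le k$ literals. Its variables lie in distinct blocks $j_1,\dots,j_\ell$, in slots belonging to symbols $\sigma_1,\dots,\sigma_\ell$. Call a tuple $(S_1,\dots,S_\ell)$ of $p$-subsets of $[s]$ *falsifying* if, for every $i$, the relevant bit of $\varphi_{\sigma_i}(S_i)$ makes the $i$th literal false.

For each falsifying tuple, let $x$ equal $u(\sigma_i,S_i)$ on block $j_i$ for each $i$, and $0$ on all other blocks. Require
$$\operatorname{agr}(x,z)\ge(J-\ell)p+1. \tag{9}$$
Suppose that all blocks of $z$ are balanced. The other blocks contribute exactly $(J-\ell)p$ to the agreement. By (7), constraint (9) therefore fails exactly when $z_{j_i}^{-1}(\sigma_i)=S_i$ for all $i$. Hence all constraints of the clause hold if and only if the encoded assignment satisfies the clause.

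It follows that (8) and (9) have a common solution if and only if the formula is satisfiable. The number of constraints is at most $q^2J+DNs^{pk}\le Nq^{O(1)}$.

*Step 4: equalize the radii.* Put $d=J(s-p)+kp$. Each constraint has the form $\Delta(x,z)\le d-g$ with $0\le g\le kp$. Specifically, $g=kp$ for (8), and $g=(k-\ell)p+1$ for (9).

Append $2kp$ new coordinates. Replace each constraint by two input strings $xv$ and $xv'$, where $v,v'\in\{0,1\}^{2kp}$ have weight $g$ and disjoint supports. Since $\Delta(v,v')=2g$, every suffix is at distance at least $g$ from one of $v,v'$. The all-zero suffix is at distance exactly $g$ from both. So the resulting instance has a center at radius $d$ if and only if the constraints have a common solution.

Finally, $L=Js+2kp\le(1+\delta)N/\log q+O(q)$, and
$$d=(1-1/q)Js+kp\le(1-1/q)L. \qquad ∎$$

We use the Sparsification Lemma of Impagliazzo, Paturi and Zane [11] in its bounded-occurrence form (see also [5, 10]).

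> For all $k$ and $\delta>0$ there is a $D$ such that every $k$-CNF formula on $N$ variables can be written, in time $2^{\delta N}\mathrm{poly}(N)$, as a disjunction of at most $2^{\delta N}$ $k$-CNF formulas on the same variables, in each of which every variable occurs in at most $D$ clauses.

**Proof of Theorem 3.** Suppose that such an algorithm exists, where we may assume $\varepsilon<1$. Put $\delta=\varepsilon/8$. By SETH, choose $k$ such that $k$-SAT has no $O(2^{(1-\varepsilon/2)N})$ algorithm.

Given a $k$-CNF formula on $N$ variables, let $L$ be the least integer with $L\log q(L)\ge(1+2\delta)N$, and put $q=q(L)$. Regularity gives
$$L\log q=(1+2\delta+o(1))N,\qquad q=o(L),\qquad L=O(N).$$
Sparsify the formula, and apply Proposition 10 to each resulting formula. Each application takes time $2^{o(N)}$ and produces $\mathrm{poly}(N)$ strings. For large $N$, their length is at most
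$$\frac{1+\delta}{1+2\delta}\,L+o(L)\le L.$$
Pad all strings with zeros to length exactly $L$. This preserves both the answer and the inequality $d\le(1-1/q)L$. If $q$ is constant, then also $n=O(N)=O(L)$.

Running the supposed algorithm on all these instances decides the original formula in time
$$2^{\delta N+(1-\varepsilon)(1+2\delta)N+o(N)}=O\big(2^{(1-\varepsilon/2)N}\big).$$
This contradicts the choice of $k$. ∎

## 6. Closest Substring

In **Closest Substring**, the $n$ input strings have lengths between $L$ and $M$. We seek $z\in\Sigma^L$ such that each input has a length-$L$ substring within distance $d$ of $z$. Marx [15] gave an algorithm with running time $f(q,d)\,(nM)^{O(\log d)}$. Ma and Sun [14] obtained $f=(16q)^d$, which was refined in [2]. We determine the optimal base for algorithms of this form.

**Corollary 11.** Fix $q\ge2$ and $0<\varepsilon<1$. Closest Substring can be solved deterministically in time
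$$(\beta_q+\varepsilon)^d\,M^{\log d+O(1)}\,\mathrm{poly}(n).$$
Under SETH, it cannot be solved in time $(\beta_q-\varepsilon)^d(nM)^{O(\log d)}$.

*Proof.* Use the algorithm of Section 4 with constant $R$ and $m$. At the root, branch over the length-$L$ substrings of the first input.

Whenever the current string $y$ is not a solution, some input has all its length-$L$ substrings at distance greater than $d$ from $y$. Branch over these at most $M$ substrings as the violated string $x$. For any fixed solution $z$, one branch has $\Delta(x,z)\le d$, so the correctness proofs apply unchanged.

The cost bounds of Lemmas 7 and 8 hold for every choice of $x$. Each branching level therefore multiplies the running time bound by at most $M$, and there are at most $T+\log d+2$ such levels. This proves the upper bound.

For the lower bound, Closest String is the case $M=L$. On the instances of Theorem 3 with $n\le CL$, we have $(nM)^{O(\log d)}=2^{o(L)}$ and $\beta_q^d\le q^L$. A faster algorithm would thus contradict Theorem 3. ∎
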